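\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lmm}[thrm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfntn}[thrm]{Definition}
\newtheorem{rmrk}[thrm]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Hk}{\mathcal H^{k}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\spt}{spt}
\newcommand{\step}[2]{\par\smallskip\noindent\textit{Step #1} \ \textbf{#2}\\}

\title{The minimal cost of switching for the Allen--Cahn equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We steer the Allen--Cahn equation on the torus from one stable phase to the other, in a prescribed time, by a control acting everywhere. In dimensions two and three, we prove that the minimal cost converges in the sharp interface limit. Its limit is the minimum of the reduced action of Kohn, Otto, Reznikoff and Vanden-Eijnden over weak evolutions of interfaces.

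The missing half of this statement was the upper bound, so far available only for smooth evolutions. We obtain it for every evolution of finite action, in every dimension.
\end{abstract}

\maketitle

\section*{Introduction}

This paper concerns the cheapest way to switch the Allen--Cahn equation between its two stable phases in a given time, as the width $\eps$ of the interfaces tends to zero. The cost is the large deviation functional of the equation perturbed by a weak noise \cite{FJ,HW}. Its minimum measures how rare a spontaneous switch is, and the optimal states are the most likely switching paths.

In \cite{KORV}, R.V. Kohn, F. Otto, M.G. Reznikoff and E. Vanden-Eijnden formally derived a reduced action for moving hypersurfaces, in which nucleation competes with propagation, and proposed it as the limit problem. They proved upper and lower bounds for the minimal cost which agree in scaling. Our aim, in dimensions two and three, is to
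\begin{enumerate}
\item show that the minimal cost has a limit, for every time horizon;
\item identify this limit, and the limits of the optimal states, by minimizing the reduced action.
\end{enumerate}

The one-dimensional problem was solved in \cite{KRT}; see also \cite{WT}. In dimensions two and three, the closest work is that of L. Mugnai and M. R\"oger \cite{MR}. Building on the theorem of M. R\"oger and R. Sch\"atzle \cite{RS}, they extended the reduced action to evolving varifolds and proved the lower bound. L. Bertini, P. Butt\`a and A. Pisante \cite{BBP} sharpened the nucleation term, and the reduced problem itself was studied in \cite{MaR}. The upper bound of \cite{KORV}, however, applies only to evolutions which are smooth between nucleations. Evolutions of finite action may have crossings, multiple sheets and infinitely many changes of topology, and the theorem needed to approximate them by smooth ones is not available, as noted in \cite[Section 1]{BBP}. To our knowledge, both (1) and (2) have remained open in dimension larger than one.

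We borrow an idea from the work of D. Pighin on the turnpike property \cite{Pig}. It is the representation of the cost of a control acting everywhere as the sum of a steady cost, the squared time derivative of the state, and the variation of the energy. This identity also underlies the lower bounds of \cite{KORV,MR}; here it is used to \emph{construct} controls. A second idea, which has an analogue in the proof of the uniform bounds in \cite{Pig}, is to separate the windows where a trajectory is tame from those where it is not, and to treat the latter by controllability. Our windows are small parabolic cylinders. The comparison principle then makes an approximation theorem unnecessary: it is enough to move, at no greater cost, a set which \emph{contains} the growing phase.

\subsection*{Statement of the main results}

Let $n\ge2$, $k=n-1$, $\T=\R^n/\mathbb Z^n$ and $T>0$. Set $W(y)=\frac12(1-y^2)^2$ and $c_0=\int_{-1}^1\sqrt{2W}=\frac43$. The optimal control problem is
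\begin{equation}\label{problem}
m_\eps=\inf_u J_\eps(u),\qquad J_\eps(u)=\eps\int_0^T\!\!\int_\T u^2\,dxdt,
\end{equation}
subject to
\begin{equation}\label{state}
\begin{cases}
L_\eps y:=y_t-\Delta y+\eps^{-2}W'(y)=u&\text{in }(0,T)\times\T,\\
y(0,\cdot)=-1,\quad y(T,\cdot)=1&\text{in }\T.
\end{cases}
\end{equation}
States are strong solutions, that is, $y_t$, $\nabla^2y$ and $W'(y)$ belong to $L^2$. Write
\[
e_\eps=\frac\eps2|\nabla y|^2+\frac{W(y)}\eps,\qquad E_\eps(y)=\int_\T e_\eps\,dx,\qquad w=-\eps\Delta y+\frac{W'(y)}\eps .
\]
The representation formula of \cite[Section 2]{Pig} reads
\begin{equation}\label{repr}
J_\eps(u)=\int_0^T\!\!\int_\T\Big(\eps y_t^2+\frac{w^2}\eps\Big)dxdt+2E_\eps(y(T))-2E_\eps(y(0)).
\end{equation}
It follows by squaring $\eps u=\eps y_t+w$, because
\begin{equation}\label{cross}
y_tw=\partial_te_\eps-\dv(\eps y_t\nabla y).
\end{equation}

We now describe the limit problem. We refer to \cite{Sim} for varifolds, and write $\|\nu\|$ for the total variation of a measure $\nu$.

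\begin{dfntn}\label{def_evolution}
A \emph{switching evolution} consists of a measurable family $(\mu_t)_{t\in\R}$ of measures on $\T$ of bounded mass, a phase indicator $\chi:\R\times\T\to\{0,1\}$ and a vector field $v$, such that, with $\mu=\mu_t\,dt$:
\begin{itemize}
\item[(E1)] for a.e. $t$, $\mu_t$ is an integral $k$-varifold, with multiplicity $\theta$, unit normal $N$ and mean curvature $H$:
\[
\int\big(\dv X-N\cdot\nabla X\,N\big)\,d\mu_t=-\int H\cdot X\,d\mu_t\qquad\forall X\in C^1(\T;\R^n);
\]
moreover $v$ is normal and $v,H\in L^2(\mu)$;
\item[(E2)] for a.e. $t$, $|\nabla\chi(t)|$ is the restriction of $\Hk$ to $\{\theta\text{ is odd}\}$, and $|\partial_t\chi|\le|v|\mu$;
\item[(E3)] the distribution $\sigma=\partial_t\mu+\dv(v\mu)+(v\cdot H)\mu$ is a finite signed measure;
\item[(E4)] $\mu_t=0$ for $t\notin[0,T]$, $\chi=0$ for $t<0$, and $\chi=1$ for $t>T$.
\end{itemize}
Its \emph{reduced action} is
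\begin{equation}\label{action}
\cS=\int|v-H|^2\,d\mu+4\|\sigma^+\|.
\end{equation}
\end{dfntn}

The positive and negative parts $\sigma^+$ and $\sigma^-$ record nucleated and annihilated area. For a smooth evolution with nucleations of double sheets, $c_0\cS$ is the functional of \cite{KORV}. The weak formulation is that of \cite{MR}, with the nucleation term of \cite{BBP}. We have added the parity condition in (E2), which is anticipated in \cite{BBP}. Since $\int d\sigma=\int v\cdot H\,d\mu$, formula \eqref{repr} has the sharp counterpart
\[
\cS=\int\big(|v|^2+|H|^2\big)\,d\mu+2\|\sigma\|.
\]

\subsubsection*{Convergence of the minimal cost}

\begin{thrm}\label{th_main}
Let $n\in\{2,3\}$ and $T>0$. The reduced action attains its minimum over the switching evolutions, and
\[
\lim_{\eps\to0}m_\eps=c_0\min\cS .
\]
If $J_\eps(u_\eps)-m_\eps\to0$ then, along a subsequence, $y_\eps\to2\chi-1$ in $L^1$ and $e_\eps\,dxdt\rightharpoonup c_0\mu$, for some minimizer of $\cS$. Every minimizer satisfies $v=H$ at $\mu$-a.e. point where $\theta\ge2$.
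\end{thrm}

The last assertion says that no control is spent on multiple sheets.

\subsubsection*{Upper bound for arbitrary evolutions}

The main step holds in every dimension and requires no regularity.

\begin{thrm}\label{th_upper}
Let $n\ge2$. For every switching evolution, there are controls $u_\eps$, with states $-1\le y_\eps\le1$ satisfying \eqref{state}, such that
\[
\limsup_{\eps\to0}J_\eps(u_\eps)\le c_0\Big[\int\frac{|v-H|^2}{\theta}\,d\mu+4\|\sigma^+\|\Big]\le c_0\cS .
\]
Moreover, $y_\eps\to1$ in measure on $\{\chi=1\}\cap((0,T)\times\T)$.
\end{thrm}

The proof of Theorem \ref{th_upper} has four ingredients:
\begin{enumerate}
\item subsolutions yield controls, and by \eqref{repr} a small loss of time is harmless (Lemma \ref{lm_comparison});
\item again by \eqref{repr}, a small droplet can be created for four times its area (Lemma \ref{lm_droplet});
\item the cylinders where the action concentrates can be covered by droplets, at total cost close to $4\|\sigma^+\|$ (Lemmas \ref{lm_nucl} and \ref{lm_bad});
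\item elsewhere, a level set of a mollification of $\mu$ is a subsolution of mean curvature flow, forced essentially by a local average of $v-H$ (Lemma \ref{lm_contact}).
\end{enumerate}
Let us comment on (4). The curvature of a level set mollified at scale $r$ may be of order $1/r$ near crossings, and its square is then too large. We only need to bound it from one side, and only at points touched by an almost empty ball. There, the first variation along a reflected gradient of the kernel shows that the dangerous terms have the favourable sign. This is an integrated form of the superharmonicity of the distance to a minimal surface \cite{CC}. What remains is controlled by $v$ and $H$, which are \emph{separately} square integrable.

\begin{rmrk}
The restriction $n\le3$ in Theorem \ref{th_main} comes from the compactness results of \cite{MR,RS}. The static problem of \cite{RS} for $n\ge4$ is the subject of the recent preprint \cite{Will}, which we do not use.
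\end{rmrk}

Section \ref{sec_upper} contains the proof of Theorem \ref{th_upper}, and Section \ref{sec_main} that of Theorem \ref{th_main}. Open questions are collected in Section \ref{sec_open}. The parity condition for limits of states is proved in the Appendix.

\section{Proof of Theorem \ref{th_upper}}\label{sec_upper}

Fix a switching evolution and $\kappa\in(0,1)$, and set $I=[-\kappa,T+\kappa]$. Constants denoted by $C$ depend only on $n$. For $P=(t,x)$, let $Q_\rho(P)=(t-\rho^2,t+\rho^2)\times B_\rho(x)$. These are the balls of the parabolic distance. A \emph{backward neighbourhood} of $P$ is a set $(t-\rho^2,t]\times B_\rho(x)$.

\subsection{Preliminary Lemmas}

We use subsolutions in the sense of support functions, as in \cite{Cal}.

\begin{dfntn}
A \emph{barrier} is a pair of bounded upper semicontinuous functions $z\le1$ and $g\ge0$ on $I\times\T$, with $z(-\kappa,\cdot)=-1$ and the following property. For every $P=(t,x)$ with $t>-\kappa$, there is a $C^2$ function $\psi\le z$ on a backward neighbourhood of $P$, such that
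\begin{equation}\label{support}
\psi(P)=z(P),\qquad L_\eps\psi(P)\le g(P).
\end{equation}
The \emph{cost} of the barrier is $\eps\iint g^2$.
\end{dfntn}

If $(z^0,g^0)$ and $(z^1,g^1)$ are barriers, so is $(\max\{z^0,z^1\},\max\{g^0,g^1\})$. Its cost is at most the sum of the two costs.

\begin{lmm}\label{lm_comparison}
Let $(z,g)$ be a barrier with $z(T+\kappa,\cdot)=1$. There is a function $y$ on $I\times\T$, with $\max\{z,-1\}\le y\le1$, which after the affine change of time from $I$ to $[0,T]$ solves \eqref{state} with
\[
J_\eps(u)\le\Big(1+\frac{2\kappa}T\Big)\Big(\eps\iint g^2+\eps\Big).
\]
\end{lmm}

\begin{proof}[Proof of Lemma \ref{lm_comparison}]
Since $g$ is upper semicontinuous, there is a smooth $\tilde g\ge g$ with $\iint\tilde g^2\le\iint g^2+1$. Let $\phi_j:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[1+1/j,\infty)$. Let $y_j$ solve $L_\eps y_j=\tilde g\,\phi_j(y_j)$, with $y_j(-\kappa)=-1$. It is smooth and $-1\le y_j\le1+1/j$.

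We claim that $z\le y_j$. Otherwise $\exp(-3t/\eps^2)(z-y_j)$ has a positive maximum at a point $P$ with $t>-\kappa$. There $y_j<1$, so $L_\eps\psi\le L_\eps y_j$ for the function $\psi$ in \eqref{support}. As $W''\ge-2$, we get at $P$ the contradiction
\[
3\eps^{-2}(\psi-y_j)\le(\partial_t-\Delta)(\psi-y_j)\le2\eps^{-2}(\psi-y_j).
\]
By parabolic regularity, a subsequence of $y_j$ converges to a strong solution $y$ with $z\le y\le1$, whose control lies between $0$ and $\tilde g$. In particular $y(T+\kappa)=1$.

The energy vanishes at both ends of $I$, so only the two squares remain in \eqref{repr}. The change of time multiplies the first integral by $1+2\kappa/T$ and decreases the second.
\end{proof}

For a compact set $Z$, let $\capa(Z)$ be the infimum of the numbers $a$ with the following property. There are an open set $U\supset Z$ and, for all small $\eps$, barriers $(z_\eps,g_\eps)$ such that $z_\eps=1$ on $U$ and $\limsup_{\eps\to0}\eps\iint g_\eps^2\le c_0a$. This capacity is monotone and finitely subadditive.

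By cutting off $\tanh(s/\eps)$ where $\sqrt\eps\le|s|\le2\sqrt\eps$, we fix smooth nondecreasing profiles $q_\eps$ such that, for small $\eps$,
\begin{equation}\label{profile}
q_\eps(s)=\pm1\ \text{ if }\pm s\ge2\sqrt\eps,\qquad
|q_\eps''-\eps^{-2}W'(q_\eps)|\le1,\qquad \eps\int_\R(q_\eps')^2\to c_0 .
\end{equation}
Composing the profile with a distance function is the standard way to obtain sub- and supersolutions \cite{ESS}. The next proof also uses time reversal of the gradient flow, as in \cite{FJ,KORV}.

\begin{lmm}[Cost of a droplet]\label{lm_droplet}
Let $Y$ be a smooth open subset of a ball of radius $\rho_0=\min\{1/10,\sqrt\kappa/8\}$, let $Y'\subset Y$ be compact, and let $-\kappa/2\le t_1\le t_2\le T+\kappa/2$. Then
\[
\capa([t_1,t_2]\times Y')\le4\Hk(\partial Y)+(t_2-t_1)\int_{\partial Y}|H_{\partial Y}|^2\,d\Hk .
\]
In particular, for small $\rho$ and $P\in[-\kappa/4,T+\kappa/4]\times\T$,
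\begin{equation}\label{cap_cyl}
\capa\big(\overline{Q_\rho(P)}\big)\le C\rho^k .
\end{equation}
\end{lmm}

\begin{proof}[Proof of Lemma \ref{lm_droplet}]
Centre the ball at $0$. Let $y_0=q_\eps(d_Y)$, where $d_Y$ is the signed distance to $\partial Y$, positive in $Y$. By \eqref{profile} and the coarea formula,
\begin{equation}\label{prepared}
E_\eps(y_0-\eps^2)\to c_0\Hk(\partial Y),\qquad
\eps\int_\T|L_\eps y_0|^2\to c_0\int_{\partial Y}|H_{\partial Y}|^2\,d\Hk .
\end{equation}
Let $\omega$ solve $L_\eps\omega=0$, with $\omega(0)=y_0-\eps^2$. Then $-1-\eps^2\le\omega\le1$.

\step{1}{The droplet disappears}
Let $h$ be smooth, with $h(s)=s$ for $s\le3\rho_0$, $0\le h'<1$ for $s>3\rho_0$, and $h$ constant for $s\ge4\rho_0$. Set $\bar y=\tanh(b/\eps)$, with $b=2\rho_0-t/(5\rho_0)-h(|x|)$. For $s=|x|>0$,
\[
L_\eps\bar y=\frac{1-\bar y^2}\eps\Big[-\frac1{5\rho_0}+h''+\frac ks h'+\frac{2\bar y}\eps\big((h')^2-1\big)\Big].
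\]
The last term is nonnegative for $t\geq0$, since $b\le-\rho_0$ wherever $h'<1$. The sum of the other terms is positive for $s\le s_1$, for some $s_1>3\rho_0$. For $s\ge s_1$ and small $\eps$, the last term dominates. At $x=0$ the function $\bar y$ has a conical peak, which no smooth function touches from below. Hence $\bar y$ is a supersolution. For small $\eps$ we have $\omega(0)\le\bar y(0)$. At time $t_*=15\rho_0^2<\kappa/4$ we obtain $\omega(t_*)\le-\tanh(\rho_0/\eps)\le-1+\eps^2$.

\step{2}{Time reversal}
Take $\eta\in(0,\kappa/8)$, set $t_0=t_1-2\eta$ and
\[
z(t)=\begin{cases}
\omega(t_0-t)-\eps^2& t_0-t_*<t\le t_0,\\
y_0-2\eps^2(t_0+\eta-t)_+/\eta& t_0<t\le t_2+\eta,\\
-1&\text{otherwise.}
\end{cases}
\]
This function is piecewise smooth and left continuous in time, and it only jumps downwards. Together with the upper semicontinuous envelope of $(L_\eps z)_+$, computed on each piece, it is a barrier. It equals $1$ on a fixed neighbourhood of $[t_1,t_2]\times Y'$.

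On the first piece $L_\eps z=-2\omega_t(t_0-t)+O(1)$, and \eqref{repr} applied to $\omega$ gives $\eps\iint\omega_t^2\le E_\eps(y_0-\eps^2)$. On the second piece $L_\eps z=L_\eps y_0+O(1)$. We conclude by \eqref{prepared}, letting $\eps\to0$ and then $\eta\to0$. For \eqref{cap_cyl}, take for $Y$ a ball of radius $2\rho$.
\end{proof}

\subsection{Covering the nucleations}

All errors will be estimated by the finite measure
\[
\lambda=\sigma^++\big(|v|^2+|H|^2\big)\mu .
\]
By (E3), for $s<s'$ outside a null set and all $\zeta\in C^1(\T)$,
\begin{equation}\label{balance}
\int\zeta^2d\mu_{s'}-\int\zeta^2d\mu_s=\int_{(s,s')\times\T}\big(2\zeta\nabla\zeta\cdot v-\zeta^2v\cdot H\big)\,d\mu+\int_{(s,s')\times\T}\zeta^2d\sigma .
\end{equation}
If $s'-s\le1$, the inequalities of Young and Gronwall give
\begin{equation}\label{gronwall}
\int\zeta^2d\mu_{s'}\le C\int\zeta^2d\mu_s+C\|\zeta\|_{C^1}^2\,\lambda\big((s,s')\times\spt\zeta\big).
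\end{equation}
To \emph{rescale} by $r$ means to divide lengths by $r$ and times by $r^2$, and to multiply $\mu$ by $r^{-k-2}$, $v$ and $H$ by $r$, and $\sigma$ and $\lambda$ by $r^{-k}$. This preserves (E1)--(E3), hence \eqref{balance} and \eqref{gronwall}.

Let $\cP$ be the $k$-dimensional Hausdorff measure for the parabolic distance. For a finite measure $\nu\geq0$, set $\Theta(\nu,P)=\limsup_{\rho\to0}\rho^{-k}\nu(Q_\rho(P))$. We recall from \cite[2.10.19]{Fed} that
\begin{itemize}
\item[(D1)] $\cP(\{\Theta(\nu,\cdot)>a\})\le C\|\nu\|/a$;
\item[(D2)] if $A$ is Borel and $\nu(A)=0$, then $\Theta(\nu,\cdot)=0$ at $\cP$-a.e. point of $A$.
\end{itemize}

\begin{lmm}\label{lm_regular}
For $\mu$-a.e. $P$ we have $\Theta(\lambda+\sigma^-,P)=0$. Moreover, the rescalings of $\mu$ around $P$ converge to $\theta(P)\,dt\otimes\Hk|_{N(P)^\perp}$ as $r\to0$.
\end{lmm}

\begin{proof}[Proof of Lemma \ref{lm_regular}]
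A set of finite $\cP$-measure can be covered by small cylinders with $\sum\rho_i^{k+2}$ arbitrarily small. Hence almost all its time slices are $\Hk$-null, and the set is $\mu$-null. With (D1), this proves the first claim.

We may also assume that \eqref{balance} holds from and up to the time of $P$, and that the varifold at that time has an approximate tangent plane at $P$. After rescaling, \eqref{balance} gives, for $\zeta\in C^1_c(\R^n)$ and uniformly for a.e. $|t|\le R$,
\[
\Big|\int\zeta^2d\mu_t-\int\zeta^2d\mu_0\Big|\le o(1)\Big(\int_{-R}^R\!\int\zeta^2d\mu_s\,ds\Big)^{1/2}+o(1).
\]
Thus $\int\zeta^2d\mu_t$ stays bounded and has the same limit as $\int\zeta^2d\mu_0$.
\end{proof}

For $M,\rho>0$, set
\[
\cN_{M,\rho}=\big\{P:\ \mu(Q_{2\rho}(P))\le M\rho^{k+2},\ \ \lambda(Q_\rho(P))\ge\rho^k/M\big\}.
\]
Let $\cN$ be the Borel set of points which, for some $M$, belong to $\cN_{M,2^{-i}}$ for infinitely many $i\in\mathbb N$. By Lemma \ref{lm_regular}, $\mu(\cN)=0$. Hence $\lambda=\sigma^+$ on $\cN$.

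\begin{lmm}\label{lm_nucl}
For every $\eta>0$, there is a compact set $Z$ such that
\[
\capa(Z)\le(4+\eta)\|\sigma^+\|,\qquad\lambda(\cN\setminus Z)\le\eta .
\]
\end{lmm}

We shall use two compactness theorems. By \cite[6.4]{All}, integral varifolds with locally bounded mass and first variation subconverge to an integral varifold. By \cite{Wh}, if the associated flat chains modulo $2$ have no boundary, they converge to the chain associated with the limit. In particular, the parity condition in (E2) passes to such limits, when the phase indicators converge in $L^1$.

\begin{proof}[Proof of Lemma \ref{lm_nucl}]
\leavevmode
\step{1}{Reduction}
It suffices to find, for every Borel set $A\subset\cN$ with $\sigma^+(A)>0$, a compact set $Z$ such that
\begin{equation}\label{local_cover}
\capa(Z)<(4+\eta)\,\sigma^+(Z\cap A).
\end{equation}
Indeed, take a maximal family of disjoint Borel sets $A_i\subset\cN$, each contained in a compact set $Z_i$ with $\capa(Z_i)<(4+\eta)\sigma^+(A_i)$. The family is countable, and by \eqref{local_cover} it covers $\sigma^+$-almost all of $\cN$. A finite union of the $Z_i$ then proves the Lemma.

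Shrinking $A$, we may assume $\sigma^-(A)=0$. If $\cP(A)=0$, every compact subset of $A$ has zero capacity by \eqref{cap_cyl}, and \eqref{local_cover} follows. Otherwise, by (D1) and (D2), there is $P\in A$ with
\begin{equation}\label{density_point}
\Theta(\lambda,P)<\infty,\qquad
\Theta\big(\sigma^-+\sigma^+|_{A^c}+(|v|^2+|H|^2)\mu,\,P\big)=0 .
\end{equation}

\step{2}{Blow-up}
Rescale around $P$ by radii $\rho_j\to0$ such that $P\in\cN_{M,\rho_j}$, and mark rescaled objects by $j$. On $Q_2=(-4,4)\times B_2$, the measures $\mu^j$ have bounded mass and $\int(|v^j|^2+|H^j|^2)d\mu^j\to0$. Along a subsequence, $\sigma^j\rightharpoonup\tilde\sigma\ge0$, with $\tilde\sigma(\overline{Q_1})\ge1/M$.

For $\zeta\in C^1_c(B_2)$, the functions $t\mapsto\int\zeta\,d\mu^j_t$ are bounded in $BV(-4,4)$, by (E3). By (E2), the functions $\chi^j$ are bounded in $BV(Q_2)$ and $\partial_t\chi^j\to0$. Along a further subsequence, for a.e. $t$,
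\[
\mu^j_t\rightharpoonup\tilde\mu_t,\qquad\int_{B_2}|H^j|^2d\mu^j_t\to0,\qquad\chi^j(t)\to\tilde\chi\ \text{ in }L^1(B_2),
\]
where $\partial_t\tilde\mu=\tilde\sigma$ and $\tilde\chi$ does not depend on $t$. By the theorems recalled above, $\tilde\mu_t$ is a stationary integral varifold, and the set where its multiplicity is odd does not depend on $t$. Therefore, for a.e. $s<t$, the measure $\tilde\mu_t-\tilde\mu_s\ge0$ is a stationary varifold of \emph{even} multiplicity.

If such a varifold charges $B_{3/2}$, its mass in $B_2$ is at least $1/C$, by the monotonicity formula. Hence the restriction of $\tilde\sigma$ to $(-4,4)\times B_{3/2}$ is carried by finitely many time slices. On one of them, say $t=t_0$, it is a nonzero $k$-rectifiable measure of multiplicity at least $2$.

\step{3}{Conclusion}
Choose a point where this measure has an approximate tangent plane, with multiplicity at least $2$. Let $Y$ be a thin smooth convex neighbourhood of a small tangent disc. The area of $\partial Y$ is close to twice that of the disc. Hence we can arrange, for some compact $Y'\subset Y$ and then some small $h>0$, that
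\[
4\Hk(\partial Y)+2h\int_{\partial Y}|H_{\partial Y}|^2d\Hk<(4+\eta)\,\tilde\sigma\big((t_0-h,t_0+h)\times\operatorname{int}Y'\big).
\]
Let $Z$ be the set which the $j$-th rescaling maps onto $[t_0-h,t_0+h]\times Y'$. By Lemma \ref{lm_droplet}, $\rho_j^{-k}\capa(Z)$ is at most the left-hand side. Lower semicontinuity on open sets and \eqref{density_point} give \eqref{local_cover} for large $j$.
\end{proof}

From now on, $\delta$ and $r$ are small powers of $1/2$, and
\[
\beta=\delta^2,\qquad M=\beta^{-n-3}.
\]
A point $P$ is \emph{good} at scale $r$ if
\begin{equation}\label{good}
\lambda(Q_{8r}(P))\le r^k/\delta,\qquad
\lambda\big(Q_{8r}(P)\cap\cN_{M,\beta r}\big)\le\delta r^k .
\end{equation}
Good points form a closed set, because the cylinders are open. Let $\mathcal B_r$ be the closure of its complement.

\begin{lmm}\label{lm_bad}
We have $\limsup_{r\to0}\capa(\mathcal B_r)\le4\|\sigma^+\|+C\delta(1+\|\lambda\|)$.
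\end{lmm}

\begin{proof}[Proof of Lemma \ref{lm_bad}]
Take $Z$ from Lemma \ref{lm_nucl}, with $\eta=\delta^2$. Choose a maximal family of disjoint cylinders $Q_{8r}(P_i)$, $1\le i\le i_r$, which miss $Z$ and whose centres are not good. Then
\[
i_rr^k\le\delta\|\lambda\|+\delta^{-1}\lambda(\cN_{M,\beta r}\setminus Z).
\]
By Fatou's lemma, the upper limit of the last term is at most $\delta^{-1}\lambda(\cN\setminus Z)\le\delta$. Now $\mathcal B_r$ is covered by the sets $\overline{Q_{16r}(P_i)}$ and by the closed $8r$-neighbourhood of $Z$. The former are estimated by \eqref{cap_cyl}. The capacity of the latter tends to $\capa(Z)$, by definition.
\end{proof}

\subsection{A barrier at the good points}

In this subsection we rescale by $r$, so that \eqref{good} is used with $r=1$. Set $\tau=1/(20n)$ and $K(x)=(1-|x|^2)_+^4$. Fix a smooth even function $\vartheta\ge0$ of integral $1$, supported in $[-\tau/2,\tau/2]$. Define
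\[
\Phi(t,\xi)=\int\varphi\,d\mu,\qquad\text{where }\ \varphi(s,x')=\varphi_{t,\xi}(s,x')=\vartheta(s-t)K(x'-\xi).
\]
Let $\Xi(t,\xi)$ be the mean of $\chi$ over $(t-\frac\tau2,t+\frac\tau2)\times B_{1/2}(\xi)$. Then $\Phi$ is $C^3$ and $\Xi$ is continuous. For a constant $c_*=c_*(n)>0$ chosen in the next proof, let
\begin{gather*}
F=\{\Phi\ge c_*\}\cup\{\Xi\ge1/2\},\\
D(t,x)=\min\big\{|x-\xi|+n(t-s):\ (s,\xi)\in F,\ t-\tau\le s\le t\big\},
\end{gather*}
with $\min\emptyset=+\infty$. The function $D$ is lower semicontinuous. The control will move one of its sublevel sets.

For $2\le d\le6$, we call $P=(t,x)$ \emph{$d$-clear} if $\Phi\le c_*$ and $\Xi\le1/2$ on
\[
\{(s,\xi):\ t-\tau\le s\le t,\ |x-\xi|+n(t-s)\le d\}.
\]
This condition is closed in $(P,d)$, and it holds whenever $D(P)\ge d$. The following Lemma is a variant of Brakke's clearing out \cite{Bra}.

\begin{lmm}\label{lm_clear}
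Let $\delta$ be small, depending on $n$. Let $P=(t,x)$ be good and $d$-clear, and set $\Lambda=\min\{\delta,\lambda(Q_8(P))\}$. Then
\begin{equation}\label{empty}
\mu\big([t-\tfrac\tau2,t+\tfrac\tau2]\times B_{d+0.7}(x)\big)\le C\Lambda .
\end{equation}
Moreover, whenever $|\xi-x|\le d$,
\begin{equation}\label{source}
\int\varphi_{t,\xi}\,d\lambda\le C\Lambda,\qquad\Xi(t,\xi)<1/2 .
\end{equation}
\end{lmm}

\begin{proof}[Proof of Lemma \ref{lm_clear}]
Write $B[a]=B_{d+a}(x)$ and $V=[t-\frac34\tau,t+\tau]\times B[0.9]$.

\step{1}{Bounds on the mass}
Since $n\tau=0.05$, we have $\Phi\le c_*$ on $[t-\tau,t]\times B[-0.05]$. Integrating over this set, we get
\begin{equation}\label{mass_past}
\mu\big([t-\tau,t]\times B[0.94]\big)\le C_1c_*,
\end{equation}
with $C_1=C_1(n)$ independent of $c_*$. By \eqref{gronwall} and \eqref{good},
\begin{equation}\label{mass_future}
\mu\big([t-\tau,t+2\tau]\times B[0.92]\big)\le C/\delta .
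\end{equation}

\step{2}{Smallness of $\lambda$}
Let $S$ be the set of $P'\in Q_8(P)$ such that $\mu(Q_{2\beta}(P'))\le M\beta^{k+2}=\beta^{-2}$. If $P'\in S\setminus\cN_{M,\beta}$, then $\lambda(Q_\beta(P'))<\beta^k/M$. The set $S\setminus\cN_{M,\beta}$ is covered by $C\beta^{-n-2}$ such cylinders. Thus, by \eqref{good},
\[
\lambda(S)\le\delta+C\beta^n\le C\delta .
\]
For small $\delta$, \eqref{mass_future} gives $V\subset S$, so that $\lambda(V)\le C\Lambda$.

Next, $\varphi=\varphi_{t,\xi}$ is Lipschitz. Hence there is $C_2=C_2(n)$ such that $\varphi(P')\ge C_2\beta$ implies $\varphi\ge\beta$ on $Q_{2\beta}(P')$. Since $\int\varphi\,d\mu\le c_*$, such points lie in $S$. Therefore
\[
\int\varphi\,d\lambda\le C\lambda(S)+C_2\beta\lambda(Q_8(P))\le C\Lambda .
\]

\step{3}{Conclusion}
By \eqref{mass_past} and Chebyshev's inequality, there is a positive measure set of times $s\in[t-\frac34\tau,t-\frac12\tau]$ for which
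\[
\mu_s(B[0.9])\le\frac{12C_1c_*}\tau,\qquad\int_{B[0.9]}|H|^2d\mu_s\le\frac{12\lambda(V)}\tau .
\]
Let $\omega_k$ be the volume of the unit $k$-ball. We fix $c_*$ such that
\[
12C_1c_*/\tau<10^{-k}\omega_k/3,\qquad c_*<\int_{\{x_n=0\}}K\,d\Hk .
\]
For $\mu_s$-a.e. $x'\in B[0.8]$, there is then a radius $\rho<1/10$ with $\int_{B_\rho(x')}|H|\,d\mu_s>10\mu_s(B_\rho(x'))$. Otherwise $\exp(10\rho)\rho^{-k}\mu_s(B_\rho(x'))$ would be nondecreasing \cite[5.1]{All}, and $\theta\ge1$ would give $\mu_s(B_{1/10}(x'))\ge10^{-k}\omega_k/3$. By the Cauchy--Schwarz inequality, $\mu_s(B_\rho(x'))\le\int_{B_\rho(x')}|H|^2d\mu_s$ for this radius. Besicovitch's covering theorem yields $\mu_s(B[0.8])\le C\lambda(V)$. Now \eqref{gronwall} gives \eqref{empty}.

Finally, by (E2), \eqref{empty} and $|v|\le1+|v|^2$, the total variation of $\chi$ in the cylinder defining $\Xi(t,\xi)$ is at most $C\delta$. By Poincar\'e's inequality, $\Xi(t,\xi)$ is within $C\delta$ of $0$ or of $1$. As it is at most $1/2$, it is less than $1/2$.
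\end{proof}

A \emph{contact} is a pair $(P,\xi)$, where $P=(t,x)$ is good and $d$-clear for $d=|x-\xi|\in[2,6]$, and $\Phi(t,\xi)=c_*$. Contacts form a compact set. At a contact, we set $e=(x-\xi)/d$ and denote by $\Delta'$ the Laplacian in the directions orthogonal to $e$. The next estimate is the core of the proof.

\begin{lmm}[Estimate at a contact]\label{lm_contact}
Let $\delta$ be small, depending on $n$. At a contact, $\nabla\Phi(t,\xi)=-Ge$ with $G\ge c_*/2$. Moreover, for any continuous vector fields $\tilde v$ and $\tilde H$,
\begin{equation}\label{key}
\frac{(\Phi_t-\Delta'\Phi)(t,\xi)}G\le(\tilde v-\tilde H)(P)\cdot e+4\operatorname*{osc}_{Q_8(P)}\tilde v+4\operatorname*{osc}_{Q_8(P)}\tilde H+C\nu(Q_8(P))^{1/2},
\end{equation}
where $\nu=\big(|v-\tilde v|^2+|H-\tilde H|^2\big)\mu+\delta\lambda$.
\end{lmm}

\begin{proof}[Proof of Lemma \ref{lm_contact}]
Let $\varphi=\varphi_{t,\xi}$ and $a=x'-\xi$. Let $\mathcal E$ be the part of $\spt\varphi$ where $a\cdot e>-1/2$. On $\mathcal E$,
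\[
|x'-x|^2=|a-de|^2\le1+d+d^2<(d+0.7)^2 .
\]
Hence $\mu(\mathcal E)\le C\Lambda$, by \eqref{empty}. With $p=(1-|a|^2)_+$, we have
\begin{equation}\label{kernel}
\nabla K(a)=-8p^3a,\qquad\nabla^2K(a)=-8p^3\,\mathrm{Id}+48p^2\,a\otimes a .
\end{equation}

\step{1}{The gradient}
The point $\xi$ maximizes $\Phi(t,\cdot)$ on $\overline{B_d(x)}$. Therefore
\begin{equation}\label{mean}
\int\nabla\varphi\,d\mu=-\nabla\Phi(t,\xi)=Ge
\end{equation}
for some $G\ge0$. Outside $\mathcal E$, \eqref{kernel} gives $e\cdot\nabla\varphi\ge\frac12|\nabla\varphi|$ and $|\nabla\varphi|\ge4\varphi$. Setting $G_1=\int|\nabla\varphi|\,d\mu$, we get $G\ge G_1/2-C\delta$ and $G_1\ge4c_*-C\delta$. For small $\delta$,
\begin{equation}\label{nondeg}
G\ge G_1/4\ge c_*/2 .
\end{equation}

\step{2}{The curvature}
Consider the reflected gradient $X=\nabla\varphi-2(e\cdot\nabla\varphi)e$. Let $N'=N-(N\cdot e)e$. The mixed derivatives cancel in $N\cdot\nabla X\,N$, which equals $N'\cdot\nabla^2\varphi\,N'-(N\cdot e)^2\partial_e^2\varphi$. Thus
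\[
\dv X-N\cdot\nabla X\,N=\Delta'\varphi-\big[N'\cdot\nabla^2\varphi\,N'+|N'|^2\partial_e^2\varphi\big].
\]
By \eqref{kernel}, the bracket is at least $16\,\vartheta\,p^2|N'|^2\big(3(a\cdot e)^2-p\big)$. This is nonnegative on $\spt\varphi\setminus\mathcal E$, where $(a\cdot e)^2\ge1/4$ and $p\le3/4$. By (E1),
\begin{equation}\label{curv}
\Delta'\Phi(t,\xi)=\int\Delta'\varphi\,d\mu\ge-\int H\cdot X\,d\mu-C\Lambda .
\end{equation}

\step{3}{Conclusion}
By (E3) and \eqref{source},
\[
\Phi_t(t,\xi)=\int\big(\nabla\varphi\cdot v-\varphi\,v\cdot H\big)\,d\mu+\int\varphi\,d\sigma\le\int\nabla\varphi\cdot v\,d\mu+C\Lambda .
\]
Subtracting \eqref{curv}, we obtain
\[
(\Phi_t-\Delta'\Phi)(t,\xi)\le\int\big(\nabla\varphi\cdot v+X\cdot H\big)\,d\mu+C\Lambda .
\]
Note that $|X|=|\nabla\varphi|$ and, by \eqref{mean}, $\int X\,d\mu=-Ge$. If $v$ and $H$ are replaced by the constants $\tilde v(P)$ and $\tilde H(P)$, the last integral equals $G(\tilde v-\tilde H)(P)\cdot e$. By the Cauchy--Schwarz inequality, the error in this replacement is at most
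\[
G_1\Big(\operatorname*{osc}_{Q_8(P)}\tilde v+\operatorname*{osc}_{Q_8(P)}\tilde H\Big)+CG_1^{1/2}\nu(Q_8(P))^{1/2}.
\]
Since $\Lambda^2\le\delta\lambda(Q_8(P))$, estimate \eqref{key} follows from \eqref{nondeg}.
\end{proof}

Let $A$ be the compact set of points $P$ which have a contact. All contacts at $P$ have the same $d=d(P)$, since otherwise the nearer one would be an interior maximum point of $\Phi(t,\cdot)$, with $G=0$. By compactness, $d$ is continuous on $A$. Likewise,
\[
\gamma(P)=\max\Big\{\frac{(\Phi_t-\Delta'\Phi)_+}{|\nabla\Phi|}(t,\xi):\ (P,\xi)\text{ is a contact}\Big\}
\]
is bounded and upper semicontinuous on $A$.

\begin{lmm}\label{lm_support}
Let $\delta$ be small, depending on $n$, and let $P=(t,x)$ be good.
\begin{enumerate}
\item If $D(P)<2$, then $D<3$ on a backward neighbourhood of $P$.
\item If $2\le D(P)\le6$, there is a $C^2$ function $\ell\ge D$ on a backward neighbourhood of $P$, with $\ell(P)=D(P)$ and $|\nabla\ell(P)|=1$. Moreover, either $(\Delta\ell-\ell_t)(P)\le0$, or
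\[
P\in A,\qquad d(P)=D(P),\qquad(\Delta\ell-\ell_t)(P)\le\gamma(P).
\]
\end{enumerate}
\end{lmm}

\begin{proof}[Proof of Lemma \ref{lm_support}]
Let $(s,\xi)\in F$ attain the minimum defining $D(P)$.

Suppose $s<t$. Then $\ell(t',x')=|x'-\xi|+n(t'-s)$ majorizes $D$ on a backward neighbourhood of $P$. This proves (1). In case (2) we have $|x-\xi|>1$, so $\Delta\ell-\ell_t\le k-n<0$ at $P$.

Suppose $s=t$. If (1) fails, then $P$ is a limit of $3$-clear points, hence $3$-clear. Since $|x-\xi|<2$, Lemma \ref{lm_clear} gives $\Phi(t,\xi)\le C\delta<c_*$ and $\Xi(t,\xi)<1/2$. This contradicts $(t,\xi)\in F$.

In case (2), $P$ is $D(P)$-clear and $\Xi(t,\xi)<1/2$ by \eqref{source}. Hence $\Phi(t,\xi)=c_*$ and $(P,\xi)$ is a contact. Since $G>0$, the equation
\[
\Phi\big(t',x'-\ell(t',x')e\big)=c_*,\qquad\ell(P)=D(P),
\]
defines a $C^2$ function $\ell$ near $P$. The point $(t',x'-\ell e)$ belongs to $F$, so $D\le\ell$. Differentiating at $P$, we find $\nabla\ell=e$, $\ell_t=-\Phi_t/G$ and $\Delta\ell=-\Delta'\Phi/G$.
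\end{proof}

\subsection{Proof of Theorem \ref{th_upper}}

We return to the original variables. The objects of the previous subsection become $A_r$, $\Xi_r$, $D_r$, $d_r$ and $\gamma_r$, where $D$ and $d$ have been multiplied by $r$ and $\gamma$ has been divided by $r$. Let $A_r'=\{P\in A_r:\ 4r\le d_r(P)\le5r\}$.

\begin{proof}[Proof of Theorem \ref{th_upper}]
\leavevmode
\step{1}{The propagation cost}
We claim that
\begin{equation}\label{propagation}
\limsup_{r\to0}\Big(\frac1r\int_{A_r'}\gamma_r^2\,dP\Big)^{1/2}\le\Big(\int\frac{|v-H|^2}\theta\,d\mu\Big)^{1/2}+C\big(\delta\|\lambda\|\big)^{1/2}.
\end{equation}
Take $\tilde v$ and $\tilde H$ continuous with compact support, and set $f=\tilde v-\tilde H$. Let $f_r(P)$ be the maximum of $(f(P)\cdot e)_+$ over the contacts at $P$. By \eqref{key}, uniformly on $A_r$,
\[
\gamma_r(P)\le f_r(P)+o(1)+C\big(r^{-k-2}\nu(Q_{8r}(P))\big)^{1/2}.
\]
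Since $\Phi=c_*$ at a contact,
\begin{equation}\label{lower_mass}
\mu(Q_{8r}(P))\ge r^{k+2}/C\qquad\forall P\in A_r .
\end{equation}
The volume of $Q_{8r}$ is $Cr^{k+3}$. Fubini's theorem thus gives
\[
\frac{|A_r|}r\le C\|\mu\|,\qquad\frac1r\int r^{-k-2}\nu(Q_{8r}(P))\,dP\le C\|\nu\| .
\]
For the main term we write, again by Fubini's theorem,
\[
\frac1r\int_{A_r'}f_r^2\,dP=\int R_r\,d\mu,\qquad
R_r(P_0)=\frac1r\int_{A_r'\cap Q_{8r}(P_0)}\frac{f_r(P)^2}{\mu(Q_{8r}(P))}\,dP .
\]
By \eqref{lower_mass}, $R_r\le C\sup|f|^2$.

Fix $P_0$ as in Lemma \ref{lm_regular} and rescale around it; $\theta$, $N$ and $f$ are now evaluated at $P_0$. The functions $\Phi$ converge locally uniformly to $\theta\,\Phi_0(\xi\cdot N)$, where
\[
\Phi_0(h)=\Phi_0(0)(1-h^2)_+^{4+k/2},\qquad\Phi_0(0)>c_* .
\]
Let $h_0\in(0,1)$ solve $\theta\,\Phi_0(h_0)=c_*$. For any limit $((t,x),\xi)$ of contacts, $|\xi\cdot N|=h_0$ and the ball $B_d(x)$ misses the slab $\{|x'\cdot N|<h_0\}$. Hence $e=\pm N$ and $x\cdot N=\pm(h_0+d)$, with the same sign.

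Let $S(h)$ be the $n$-dimensional area of $Q_8(0)\cap\{x\cdot N=h\}$. The limit of the rescaled measures gives to $Q_8(t,x)$ the mass $\theta S(x\cdot N)$. By Fatou's lemma,
\[
\limsup_{r\to0}R_r(P_0)\le\sum_\pm(\pm f\cdot N)_+^2\int_{h_0+4}^{h_0+5}\frac{S(h)}{\theta S(h)}\,dh\le\frac{|f|^2}\theta .
\]
A second use of Fatou's lemma bounds the left-hand side of \eqref{propagation} by $(\int|f|^2\theta^{-1}d\mu)^{1/2}+C\|\nu\|^{1/2}$. Letting $\tilde v\to v$ and $\tilde H\to H$ in $L^2(\mu)$, we get \eqref{propagation}.

\step{2}{The barrier}
Fix a small $r$. For $a\in[4r,5r]$ and $2\sqrt\eps<r$, set on $I\times\T$
\[
z^1=q_\eps(a-D_r),\qquad
g^1=\begin{cases}1+q_\eps'(a-d_r)\,\gamma_r&\text{on }A_r,\\1&\text{elsewhere.}\end{cases}
\]
Both functions are upper semicontinuous. By (E4), $z^1(-\kappa)=-1$ and $z^1(T+\kappa)=1$.

Condition \eqref{support} holds at every good point $P$. If $D_r(P)>6r$, take $\psi=-1$. If $D_r(P)<2r$, take $\psi=1$, which is allowed by Lemma \ref{lm_support}(1). Otherwise take $\psi=q_\eps(a-\ell)$, with $\ell$ given by Lemma \ref{lm_support}(2) in the original variables. By \eqref{profile}, at $P$,
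\[
L_\eps\psi\le q_\eps'(a-\ell)(\Delta\ell-\ell_t)+1\le g^1 .
\]
We average the cost over $a\in[4r,5r]$. By \eqref{profile}, there is a choice $a=a_\eps$ for which
\begin{equation}\label{cost1}
\limsup_{\eps\to0}\eps\iint(g^1)^2\le\frac{c_0}r\int_{A_r'}\gamma_r^2\,dP .
\end{equation}

Next, take barriers $(z^0,g^0)$ with $z^0=1$ near $\mathcal B_r$ and limiting cost at most $c_0(\capa(\mathcal B_r)+\delta)$. Set $z=\max\{z^0,z^1\}$ and $g=\max\{g^0,g^1\}$. Every point where $z^1>z^0$ is good. Hence $(z,g)$ is a barrier, and $z(T+\kappa)=1$.

\step{3}{Conclusion}
Apply Lemma \ref{lm_comparison} to $(z,g)$. Let $\eps$, $r$, $\delta$ and $\kappa$ tend to zero, in this order. By \eqref{cost1}, \eqref{propagation} and Lemma \ref{lm_bad}, the iterated upper limit of the costs satisfies the required bound.

Moreover, $z=1$ on $\{\Xi_r\ge1/2\}$, the functions $\Xi_r$ converge to $\chi$ in $L^1(I\times\T)$, and the change of time tends to the identity as $\kappa\to0$. Therefore the iterated limit of $\int_0^T\!\int_\T\chi\,(1-y)$ is zero. A diagonal argument completes the proof.
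\end{proof}

\section{Proof of Theorem \ref{th_main}}\label{sec_main}

Here $n\in\{2,3\}$. We extend states by $-1$ for $t<0$ and by $1$ for $t>T$.

\subsection{Preliminary Lemmas}

We first recall what is known. Let $y_\eps$ be smooth states of bounded cost. By \eqref{repr}, applied on each interval $(0,t)$, both $\sup_tE_\eps(y_\eps(t))$ and $\iint(\eps(\partial_ty_\eps)^2+w_\eps^2/\eps)$ are bounded. By \cite[Sections 4--7]{MR}, the following holds along a subsequence. The periodic case is covered by a remark in Section 2 there, and the normalization of $W$ only rescales $\eps$.
\begin{itemize}
\item[(M1)] There is $\chi$, with values in $\{0,1\}$, such that $y_\eps\to2\chi-1$ in $L^1_{\rm loc}(\R\times\T)$, and in $L^1(\T)$ for a.e. $t$. For a.e. $t$, $e_\eps(t)\,dx\rightharpoonup c_0\mu_t$, where $\mu_t\ge|\nabla\chi(t)|$ is an integral varifold with mean curvature $H\in L^2(\mu)$.
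\item[(M2)] There is a normal field $v\in L^2(\mu)$ such that, as measures in space-time,
\[
e_\eps\rightharpoonup c_0\mu,\quad\eps|\nabla y_\eps|^2\rightharpoonup c_0\mu,\quad
-\eps\,\partial_ty_\eps\nabla y_\eps\rightharpoonup c_0v\mu,\quad w_\eps\nabla y_\eps\rightharpoonup c_0H\mu .
\]
The phase boundary moves with velocity $v$; in particular $|\partial_t\chi|\le|v|\mu$.
\end{itemize}
We also use \cite[Section 4]{RS}.
\begin{itemize}
\item[(M3)] Fix $t$ as in (M1). Along any subsequence for which $\int_\T w_\eps(t)^2/\eps$ is bounded, the energy is equipartitioned and the diffuse varifolds converge, so that $\eps\nabla y_\eps\otimes\nabla y_\eps(t)\,dx\rightharpoonup c_0N\otimes N\mu_t$.
\end{itemize}

\begin{lmm}\label{lm_parity}
For a.e. $t$, $|\nabla\chi(t)|$ is the restriction of $\Hk$ to $\{\theta\text{ is odd}\}$.
\end{lmm}

This is proved in the Appendix. The next Lemma is essentially the lower bound of \cite{MR,BBP}; we give the short argument in our notation.

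\begin{lmm}\label{lm_lower}
The limit is a switching evolution, and $c_0\cS\le\liminf J_\eps(u_\eps)$ along the subsequence.
\end{lmm}

\begin{proof}[Proof of Lemma \ref{lm_lower}]
Set $a_\eps^\pm=\sqrt\eps\,\partial_ty_\eps\pm w_\eps/\sqrt\eps$. Passing to a further subsequence, we assume that $J_\eps(u_\eps)=\iint(a_\eps^+)^2$ tends to its lower limit and that $(a_\eps^\pm)^2\rightharpoonup c_0\alpha^\pm$. For a continuous vector field $X$,
\[
(a_\eps^\pm)^2\ge-2a_\eps^\pm\sqrt\eps\,\nabla y_\eps\cdot X-\eps|\nabla y_\eps|^2|X|^2 .
\]
By (M2), $\alpha^\pm\ge\big(2(v\mp H)\cdot X-|X|^2\big)\mu$. Letting $X\to v\mp H$ in $L^2(\mu)$, we see that
\[
\pi^\pm=\alpha^\pm-|v\mp H|^2\mu\ge0 .
\]
Since $(a_\eps^+)^2-(a_\eps^-)^2=4w_\eps\partial_ty_\eps$, identity \eqref{cross} gives $\alpha^+-\alpha^-=4\big(\partial_t\mu+\dv(v\mu)\big)$. This means $4\sigma=\pi^+-\pi^-$. Thus (E3) holds, $4\sigma^+\le\pi^+$ and $\cS\le\|\alpha^+\|$. Conditions (E1) and (E2) follow from (M1), (M2) and Lemma \ref{lm_parity}, and (E4) follows from the extension of the states.
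\end{proof}

\subsection{Proof of Theorem \ref{th_main}}

\begin{proof}[Proof of Theorem \ref{th_main}]
Switching evolutions exist: nucleate a flat double sheet at time $0$, and move its two halves apart at constant speed until they meet again at time $T$. By Theorem \ref{th_upper},
\begin{equation}\label{limsup}
\limsup_{\eps\to0}m_\eps\le c_0\inf\cS<\infty .
\end{equation}
Take any sequence $\eps\to0$ and controls with $J_\eps(u_\eps)-m_\eps\to0$. For $n\le3$, the cost and the energy density depend continuously on $y\in H^1(0,T;L^2)\cap L^2(0,T;H^2)$. After a slight compression of time and a mollification, we may therefore assume that the extended states are smooth, without changing the limits of costs, states or energy measures.

Along a subsequence, Lemma \ref{lm_lower} provides a switching evolution with $c_0\cS\le\liminf m_\eps$. By \eqref{limsup} it is a minimizer, and $m_\eps\to c_0\min\cS$ along this subsequence. As the sequence was arbitrary, the whole family converges.

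Finally, Theorem \ref{th_upper} applied to any minimizer gives $\int|v-H|^2d\mu\le\int|v-H|^2\theta^{-1}d\mu$. Hence $v=H$ at $\mu$-a.e. point where $\theta\ge2$.
\end{proof}

\begin{rmrk}
A tracking term as in \cite{Pig}, with target $1$, can be included. Let $b\ge0$ and let $\omega_0\subset\T$ be open. Add $b\int_0^T\!\int_{\omega_0}|y-1|^2$ to $J_\eps$, and $4b\int_0^T\!\int_{\omega_0}(1-\chi)$ to $c_0\cS$. The minima still converge, by Fatou's lemma and the last assertion of Theorem \ref{th_upper}.
\end{rmrk}

\section{Conclusions and open problems}\label{sec_open}

We have identified the sharp interface limit of the minimal switching cost on the torus, in dimensions two and three and for every time horizon (Theorem \ref{th_main}). The upper bound holds for all evolutions of finite action and in every dimension (Theorem \ref{th_upper}). The following questions are not answered by our argument.

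\subsection{The full $\Gamma$-limit}
The states of Theorem \ref{th_upper} dominate the given evolution, but need not converge to it. This suffices for the switching problem, because the target is the larger phase. It does not identify the $\Gamma$-limit of $J_\eps$ along a prescribed path. Nor have we shown that $\min\cS$ is the infimum of $\cS$ over smooth evolutions.

\subsection{Structure of the optimal evolutions}
Theorem \ref{th_main} reduces the description of the most likely switching paths to a geometric problem. It is expected in \cite{MR} that minimizers nucleate only at the initial time. We do not know whether this is true, nor which spatial pattern is optimal as $T\to0$.

\subsection{Other boundary conditions and systems}
In a bounded domain, Lemma \ref{lm_contact} would need a version up to the boundary. For systems and for conserved dynamics, formula \eqref{repr} has analogues, but the comparison principle is lost.

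\appendix

\section{Parity of the multiplicity}

For critical points, the parity of the multiplicity is due to J.E. Hutchinson and Y. Tonegawa \cite{HT}. We prove it under the present bounds by restricting to lines. Step 2 is the argument of Allard's strong constancy lemma \cite{All2}.

\begin{proof}[Proof of Lemma \ref{lm_parity}]
\leavevmode
\step{1}{Blow-up}
By Fatou's lemma, for a.e. $t$ there is a subsequence as in (M3). Fix such a time and omit it. We may assume that $w_\eps^2/\eps$ converges to a measure $\alpha$. At $\mu$-a.e. point, the following properties hold:
\begin{itemize}
\item $\mu$ has an approximate tangent plane, say $\{x_n=0\}$, with multiplicity $\theta$, and the point is a Lebesgue point of $N\otimes N$;
\item $\alpha(B_\rho)=O(\rho^k)$;
\item the blow-ups of $\chi$ converge to constants $\chi^\pm\in\{0,1\}$ on $\{\pm x_n>0\}$, which differ exactly when the point is in the reduced boundary of $\{\chi=1\}$.
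\end{itemize}
Since $|\nabla\chi|\le\mu$, it suffices to show that $\theta$ is odd if and only if $\chi^+\ne\chi^-$.

Write $x=(\bar x,x_n)$, and let $\bar\nabla$, $\overline{\dv}$ and $\bar\Delta$ act on $\bar x$. Rescaling and a diagonal argument give $\eps_j\to0$ and smooth functions $y_j$ on $B_4$ such that $y_j\to2\chi^\pm-1$ a.e. on $\{\pm x_n>0\}$ and
\begin{equation}\label{flat}
e_j\,dx\rightharpoonup c_0\theta\,\Hk|_{\{x_n=0\}},\qquad
\int_{B_4}\Big(\eps_j|\bar\nabla y_j|^2+\frac{w_j^2}{\eps_j}\Big)dx\to0 .
\end{equation}
Multiply the definition of $w_j$ by $-\eps_j^2\,\overline{\dv}(\zeta^2\bar\nabla y_j)$, where $\zeta\in C_c^\infty(B_4)$ equals $1$ on $B_3$. Integrating by parts and using $W''\ge-2$, we get
\begin{equation}\label{hessian}
\eps_j^3\int_{B_3}|\nabla\bar\nabla y_j|^2\le C\int_{B_4}\big(\eps_j|\bar\nabla y_j|^2+\eps_jw_j^2\big)\to0 .
\end{equation}

\step{2}{The energy on a line}
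Let $\zeta_1(\bar x)$ and $\zeta_2(x_n)$ be cut-off functions, equal to $1$ on the unit balls and supported in the balls of radius $2$. Set $p_j(\bar x)=\zeta_1\int\zeta_2\,e_j\,dx_n$. From the identity
\[
\nabla e_j=\dv(\eps_j\nabla y_j\otimes\nabla y_j)+w_j\nabla y_j
\]
and \eqref{flat}, we obtain $\bar\nabla p_j=\overline{\dv}X_j+b_j$. Here $b_j$ is bounded in $L^1(\R^k)$,
\[
X_j=\zeta_1\int\zeta_2\,\eps_j\bar\nabla y_j\otimes\bar\nabla y_j\,dx_n\to0\quad\text{in }L^1(\R^k),
\]
and both are supported in a fixed ball. If $\Gamma$ is the fundamental solution of $\bar\Delta$, then $p_j=\bar\nabla^2\Gamma*X_j+\bar\nabla\Gamma*b_j$.

The first term tends to zero in distributions, and also in measure by the weak $(1,1)$ Calder\'on--Zygmund estimate. The second term is precompact in $L^1_{\rm loc}$. Hence $p_j$ converges in measure to its distributional limit $c_0\theta\zeta_1$.

By Fubini's theorem, \eqref{flat} and \eqref{hessian}, we can now choose a subsequence, a point $|\bar x|<1$ and $h\in(\frac12,1)$ such that the functions $Y_j(s)=y_j(\bar x,\eps_js)$, defined for $|s|\le h/\eps_j$, satisfy
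\begin{gather*}
\int\Big(\frac{(Y_j')^2}2+W(Y_j)\Big)ds\to c_0\theta,\qquad\|Y_j''-W'(Y_j)\|_{L^2}\to0,\\
Y_j(\pm h/\eps_j)\to2\chi^\pm-1,
\end{gather*}
and their energy on $\{|s|\ge1/(2\eps_j)\}$ tends to zero.

\step{3}{Counting the transitions}
These bounds imply that $Y_j$ and $Y_j'$ are uniformly bounded. Each point where $|Y_j|\le9/10$ therefore has a definite amount of energy within unit distance. Along a subsequence, all such points stay at bounded distance from $m$ of them, for some $m\ge0$. These $m$ points diverge from each other and from the endpoints.

Around each of them, $Y_j$ converges in $C^1_{\rm loc}$ to a nonconstant solution of $Y''=W'(Y)$ of finite energy. This is a translate of $\pm\tanh$, and has energy $c_0$.

Remove the intervals of radius $R$ centred at the $m$ points. On each remaining interval $\pm Y_j>9/10$, so that $W'(Y_j)(Y_j\mp1)$ dominates both $W(Y_j)$ and $(Y_j\mp1)^2$. Multiplying $Y_j''-W'(Y_j)$ by $Y_j\mp1$, we bound the energy there by $C\|Y_j''-W'(Y_j)\|_{L^2}^2$ plus boundary terms. All of these vanish as $j\to\infty$ and then $R\to\infty$.

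Thus $\theta=m$. Each transition changes the sign of $Y_j$, so $m$ is odd if and only if $\chi^+\ne\chi^-$.
\end{proof}

\end{document}
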